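\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\kk}{K}
\newcommand{\Ko}{\operatorname{K}_0}
\newcommand{\gH}{\operatorname{H}}
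\newcommand{\rH}{\widetilde{\operatorname{H}}}
\newcommand{\rC}{\widetilde{\operatorname{C}}}
\newcommand{\cpl}{\preccurlyeq}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbb{R}Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\parindent0mm
\parskip1ex

\title[Phantoms in Picard rank two]
{Phantoms on toric Fano varieties of Picard rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kuznetsov's fullness conjecture fails for smooth toric Fano
varieties of Picard rank two, although it holds for line bundles on these
varieties by a theorem of Altmann and Witt. More precisely, in
characteristic zero the derived categories of suitable split projective
bundles over projective space contain (a) any given dg category with a full
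exceptional sequence defined over the rationals, (b) exceptional sequences
of maximal length which are not full, (c) phantoms.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}

\subsection{Maximal versus full exceptional sequences}
Let $\CD(X)$ denote the bounded derived category of coherent sheaves on a
smooth projective variety $X$ over a field $\kk$. Objects $E_1,\ldots,E_N$
of $\CD(X)$ form an {\em exceptional sequence} if
$$
\Hom^\bullet(E_i,E_i)=\kk\quad\mbox{and}\quad
\Hom^\bullet(E_j,E_i)=0\;\mbox{ for }j>i.
$$
The sequence is {\em full} if it generates $\CD(X)$, and {\em maximal} if
$N=\rk\Ko(X)$. Kuznetsov~\cite[Conjecture 1.10]{Kuz} proposed the following
statement.

{\bf Fullness Conjecture.}
If $\CD(X)$ has a full exceptional sequence, then all of its maximal
exceptional sequences are full.

The orthogonal complement of a sequence violating the conjecture is a
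{\em phantom}, that is, a nonzero admissible subcategory with trivial
Grothendieck group. Krah~\cite{Krah} found such a sequence on the blow-up of
$\PP^2_\C$ in ten general points. Further examples are now known on other
rational surfaces of large Picard rank~\cite{MXY,HLSZ} and for directed dg
quivers with three vertices~\cite{LiuShen}. On the other hand, del Pezzo
surfaces carry no phantoms~\cite{Pir}. One may therefore hope to rescue the
conjecture by asking $X$ to be Fano, or toric, or of small Picard rank. We
prove that it fails even for toric Fano varieties of Picard rank two.

\subsection{Toric varieties of Picard rank two}
\label{subsec:IntroPic2}
By Kleinschmidt's classification~\cite{Kle}, the smooth projective toric
varieties of Picard rank two are the projective bundles
$$
X(\ell_1,\ell_2;e):=\Proj\Sym\Big(\bigoplus_{j=1}^{\ell_2}
\CO_{\PP^{\ell_1-1}}(-e_j)\Big)\longrightarrow\PP^{\ell_1-1}
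$$
with $\ell_1,\ell_2\geq2$ and integers $0\leq e_1\leq\ldots\leq e_{\ell_2}$.
Each of them has a full exceptional sequence of $\ell_1\ell_2$ line bundles.

This class has supplied much of the evidence for the conjecture in higher
dimension. After the low-dimensional cases in~\cite{LYY,Lee}, Altmann and
Witt~\cite{AW} classified the maximal exceptional sequences of {\em line
bundles} on every $X(\ell_1,\ell_2;e)$ and proved that they are full.
Related fullness theorems for line bundles hold on toric Fano
stacks~\cite{BW} and on point-hyperplane flag varieties~\cite{AHW,Yang}.
These results leave open the conjecture itself, which allows arbitrary
objects.

Our theorems concern the varieties whose twists have enough large gaps. For
$n\geq1$ we call $X(\ell_1,\ell_2;e)$ {\em $n$-lacunary} if
$$
\ell_2\geq2^n,\qquad \ell_1>\ell_2\,e_{\ell_2},\qquad
e_{r+1}>2r^2e_r\;\mbox{ for }r=1,2,4,\ldots,2^{n-1}.
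$$
The second inequality makes the variety Fano, see
Subsection~\eqref{subsec:Cox}. The third holds for instance for
$e_j=(2j)!$. In particular, there are infinitely many $n$-lacunary varieties
for each $\ell_2\geq2^n$.

\subsection{The fullness conjecture fails in Picard rank two}
Our main result is the following.

{\bf Theorem A [see Theorem~\ref{thm:Phantom}].}
{\em There is an integer $n_0$ such that, over any field of characteristic
zero, every $n_0$-lacunary variety carries a maximal exceptional sequence
which is not full. In particular, there are smooth toric Fano varieties of
Picard rank two whose derived category contains a phantom.}

Thus the restriction to line bundles in~\cite[Theorem E]{AW} cannot be
removed. The only smooth projective toric varieties of smaller Picard rank
are the projective spaces.

\subsection{Picard rank two is universal}
Theorem~A comes from a general embedding theorem. Call a subcategory of
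$\CD(X)$ {\em completable} if it is generated by a subsequence of some full
exceptional sequence.

{\bf Theorem B [see Theorem~\ref{thm:Universal}].}
{\em Let $\CT$ be a proper, dg enhanced triangulated category over $\Q$ with
a full exceptional sequence. Then there is an $n$ such that for every field
$\kk\supseteq\Q$ and every $n$-lacunary variety $X$ over $\kk$, the category
$\CT_\kk$ is equivalent to a completable subcategory of $\CD(X)$.}

For example, $\CT$ may be the derived category of a Grassmannian, of the
blow-up of $\PP^2$ in any finite set of rational points, or of an acyclic
quiver with admissible relations over $\Q$. The closest earlier result is
Orlov's theorem~\cite[Section 5]{Orl16} that a category with a full
exceptional sequence embeds into an iterated projective bundle. There the
number of iterations grows with the length of the sequence, and the bundles
are built from the category. In Theorem~B a single split bundle suffices,
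and it depends on $\CT$ only through the number $n$.

\subsection{Lacunary varieties contain cubes}
The geometric heart of the paper is a statement valid in all
characteristics. Let $B_n$ be the poset of subsets of $\{1,\ldots,n\}$, and
let $\CD(B_n)$ be the derived category of commutative $n$-dimensional cubes
of vector spaces.

{\bf Theorem C [see Theorem~\ref{thm:Cubes}].}
{\em If $X$ is $n$-lacunary, then $\CD(B_n)$ is equivalent to a completable
subcategory of $\CD(X)$.}

The proof doubles the cube $n$ times. An object on a $\PP^{r-1}$-bundle can
be resolved by line bundles from any $r$ consecutive rows of the Picard
lattice. We resolve the same objects in two adjacent blocks of $r$ rows, and
then add $r$ new fibre coordinates. If the new twists are large, these
coordinates contribute no morphisms between the line bundles in use. Their
only effect is to remove all morphisms from the upper block to the lower
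one. The two resolutions thereby become opposite faces of a cube of one
dimension more.

Lifting sheaves to a block of degrees is the familiar window technique,
cf.~\cite{Orl09,Seg}. The new point is to keep two windows at once and to
iterate this without raising the Picard rank.

Let us also say what we do not prove. We have not computed $n_0$. The members
of our non-full sequences are complexes, and we do not claim that they can be
chosen to be vector bundles. Finally, our method says nothing about projective
spaces or about $\PP^{\ell_1-1}\times\PP^{\ell_2-1}$.

\subsection{The example of a square}
Let $X=X\big(12,4;(0,1,3,3)\big)$. Its fibre coordinates $y_1,\ldots,y_4$
have degrees $(0,1)$, $(1,1)$, $(3,1)$, $(3,1)$ in
$\operatorname{Pic}(X)=\Z^2$. With $\CI=(y_1,y_2)$ we consider the square of
ideal sheaves
$$
\xymatrix@R=1.6em{
y_1\CI\ar[r]\ar[d]&\CI^2\ar[d]\\
y_1\CO_X\ar[r]&\CO_X.
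}
$$
The lower sheaves are $\CO(0,-1)$ and $\CO$. The upper ones have the
resolutions
\begin{align*}
\CO(-1,-3)&\to\CO(0,-2)\oplus\CO(-1,-2),\\
\CO(-1,-3)\oplus\CO(-2,-3)&\to\CO(0,-2)\oplus\CO(-1,-2)\oplus\CO(-2,-2).
\end{align*}
The first coordinates of these line bundles differ by at most two, so no
morphism between them involves $y_3$ or $y_4$. As a result, the derived
morphisms within each line of the square, and those from the upper line to
the lower one, can be computed from the same complexes on the $\PP^1$-bundle
with fibre coordinates $y_1,y_2$. There $\CI$ is the unit ideal and the two
lines coincide. The derived morphisms from the lower line to the upper one
vanish on $X$, whose fibre is $\PP^3$. Hence the four sheaves generate a copy
of $\CD(B_2)$. Up to duality, this is the result of two doubling steps.

\subsection{Plan of the paper}
Section~\ref{sec:Background} collects the categorical tools.
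Section~\ref{sec:Rect} compares line bundles with free modules over the Cox
ring, and Section~\ref{sec:Cubes} proves Theorem~C. In
Section~\ref{sec:Posets} a topological argument leads from cubes to arbitrary
exceptional sequences, which gives Theorem~B. Section~\ref{sec:Phantoms}
deduces Theorem~A with the help of Krah's example.

\section{Some background on exceptional sequences}
\label{sec:Background}

All triangulated categories are linear over a field, dg enhanced and proper.
The last condition means that $\Hom^\bullet(E,F)=\bigoplus_i\Hom(E,F[i])$ is
always finite-dimensional. Equivalences respect the enhancements. We use
freely that a subcategory generated by an exceptional sequence is admissible,
and that mutations turn an exceptional sequence into another one generating
the same subcategory~\cite{Bon}.

\subsection{Completable subcategories}

\begin{definition}
A subcategory $\CA\subseteq\CB$ is {\em completable} if it is generated by a
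subsequence of a full exceptional sequence of $\CB$. We write $\CA\cpl\CB$ if
$\CA$ is equivalent to a completable subcategory of $\CB$.
\end{definition}

\begin{lemma}
\label{lem:Compl}
Let $\CA\subseteq\CB$ be completable.
\begin{enumerate}
\item[(i)] Every completable subcategory of $\CA$ is completable in $\CB$.
In particular, $\cpl$ is transitive.
\item[(ii)] Every maximal exceptional sequence of $\CA$ extends to a maximal
exceptional sequence of $\CB$. The right orthogonal of the latter in $\CB$
equals the right orthogonal of the former in $\CA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a full exceptional sequence of $\CB$ with a subsequence generating
$\CA$, and move the remaining members to the end by right mutations. This
gives an exceptional sequence $F_1,\ldots,F_m$ and a semiorthogonal
decomposition $\CB=\langle\CA,F_1,\ldots,F_m\rangle$. Thus $\CA$ is the right
orthogonal of the $F_i$, and $\rk\Ko(\CB)=\rk\Ko(\CA)+m$. Both claims follow
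by appending $F_1,\ldots,F_m$ to exceptional sequences of $\CA$.
\end{proof}

\subsection{Adding one object}
For an admissible subcategory $\CA\subseteq\CT$, the {\em projection} to
$\CA$ will always mean the right adjoint of the inclusion. We need the
simplest case of the gluing of dg categories, cf.~\cite[Section 4]{KL}
and~\cite[Section 3]{Orl16}.

\begin{lemma}
\label{lem:Glue}
Let $\CA$ have a full exceptional sequence, and let
$\CT=\langle\CA,E\rangle$ and $\CT'=\langle\CA,E'\rangle$ be semiorthogonal
decompositions with $E$ and $E'$ exceptional. If the projections of $E$ and
$E'$ to $\CA$ are isomorphic up to shift, then $\CT\simeq\CT'$.
\end{lemma}

\begin{proof}
After shifting $E'$, both projections are isomorphic to the same object $N$.
Let $G$ be the sum of a full exceptional sequence of $\CA$ and put
$A=\RHom(G,G)$. By~\cite{Kel}, $\CT$ is the category of perfect modules over
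the dg endomorphism algebra of $G\oplus E$. As $\RHom(E,G)$ is acyclic and $E$
is exceptional, this algebra is quasi-isomorphic to the triangular matrix
algebra with diagonal entries $A$ and $\kk$ and off-diagonal entry
$\RHom(G,E)$. The latter is quasi-isomorphic to $\RHom(G,N)$ as a dg
$A$-module. The same description applies to $\CT'$.
\end{proof}

\subsection{Posets}
\label{subsec:Posets}
For a finite poset $P$ let $\CD(P)=\CD_\kk(P)$ be the bounded derived
category of contravariant functors from $P$ to finite-dimensional
$\kk$-vector spaces. The indecomposable projectives are the functors $h_p$,
$p\in P$, where $h_p(q)=\kk$ if $q\leq p$ and $h_p(q)=0$ otherwise. Every
object $N$ is isomorphic to a bounded complex of finite sums of these, and
\begin{equation}
\label{eq:Yoneda}
\Hom(h_p[j],N)=\gH_j\big(N(p)\big).
\end{equation}

\begin{definition}
A {\em $P$-sequence} is a family of objects $(E_p)_{p\in P}$ with nonzero
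morphisms $f_{pq}:E_p\to E_q$ for $p\leq q$ such that
$f_{qt}\circ f_{pq}=f_{pt}$ for $p\leq q\leq t$ and
$$
\Hom^\bullet(E_p,E_q)=
\begin{cases}\kk\cdot f_{pq}&\mbox{if }p\leq q,\\0&\mbox{otherwise.}\end{cases}
$$
It is {\em completable} if the subcategory it generates is.
\end{definition}

A $P$-sequence is exceptional for every total order refining $P$. The
projectives $h_p$ form a full $P$-sequence in $\CD(P)$. Conversely, the dg
endomorphism algebra of any $P$-sequence has cohomology only in degree zero
and is therefore quasi-isomorphic to the incidence algebra of $P$. So every
$P$-sequence generates a copy of $\CD(P)$, see~\cite{Bon,Kel}.

The map $p\mapsto\{q\mid q\leq p\}$ identifies $P$ with a subposet of
$B_{\#P}$. Selecting the corresponding projectives shows that
\begin{equation}
\label{eq:PosetCube}
\CD(P)\cpl\CD(B_{\#P}).
\end{equation}

\section{Rectangles in the Picard lattice}
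\label{sec:Rect}

In this section and the next, $\kk$ is an arbitrary field and
$X=X(\ell_1,\ell_2;e)$.

\subsection{The Cox rings}
\label{subsec:Cox}
For $1\leq r\leq\ell_2$ we consider the $\Z^2$-graded ring
$$
S_r:=\kk[x_1,\ldots,x_{\ell_1},y_1,\ldots,y_r],\qquad
\deg x_i=(1,0),\quad\deg y_j=(e_j,1),
$$
and the $\PP^{r-1}$-bundle
$$
\pi:X_r:=\Proj\Sym\big(\CO(-e_1)\oplus\ldots\oplus\CO(-e_r)\big)
\to\PP^{\ell_1-1}.
$$
Thus $X_1=\PP^{\ell_1-1}$ and $X_{\ell_2}=X$. The free module $S_r(a,b)$
sheafifies to $\CO(a,b):=\pi^\ast\CO(a)\otimes\CO_\pi(b)$. We put
$s_r:=e_1+\ldots+e_r$.

The nef cone of $X$ is spanned by $(1,0)$ and $(e_{\ell_2},1)$, and the
anticanonical class is $(\ell_1+s_{\ell_2},\ell_2)$. Hence $X$ is Fano as soon
as $\ell_1>\ell_2e_{\ell_2}$. Our coordinates differ from those of~\cite{AW}
by a shear; the vector $c$ used there has the entries $e_j-e_{\ell_2}$.

We have $R\pi_\ast\CO(a,b)=0$ for $-r<b<0$, while
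$$
R\pi_\ast\CO(a,b)=\bigoplus_{\nu\in\Z_{\geq0}^r,\;|\nu|=b}
\CO\big(a-\nu_1e_1-\ldots-\nu_re_r\big)\quad\mbox{for }b\geq0.
$$
Therefore the natural map
\begin{equation}
\label{eq:Coh}
(S_r)_{(a,b)}\longrightarrow\gH^\bullet\big(X_r,\CO(a,b)\big)
\end{equation}
is bijective if $-r<b<0$, and also if $b\geq0$ and $a-be_r>-\ell_1$.

\subsection{Free modules and line bundles}
For a finite set $\Omega\subseteq\Z^2$ we define two triangulated categories,
$$
\CS_r(\Omega):=\langle S_r(u)\mid u\in\Omega\rangle
\quad\mbox{and}\quad
\CX_r(\Omega):=\langle\CO(u)\mid u\in\Omega\rangle\subseteq\CD(X_r).
$$
The first is formed inside the homotopy category of complexes of graded
$S_r$-modules. Hence
$$
\Hom^\bullet\big(S_r(u),S_r(v)\big)=(S_r)_{v-u},
$$
concentrated in degree zero. Sheafification is an exact functor
$\Phi:\CS_r(\Omega)\to\CX_r(\Omega)$.

We order $\Z^2$ vertically, that is, first by the second coordinate and then
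by the first. The modules $S_r(u)$, $u\in\Omega$, always form an exceptional
sequence in this order. For line bundles we consider the rectangles
$$
\CR_w[b,b'):=\{(i,j)\in\Z^2\mid0\leq i\leq w,\;b\leq j<b'\}.
$$
By the theorems of Beilinson~\cite{Bei} and Orlov~\cite{Orl92}, the line
bundles in each {\em standard rectangle} $\CR_{\ell_1-1}[b,b+r)$ form a full
exceptional sequence on $X_r$.

\begin{lemma}
\label{lem:IntoX}
If $1\leq h\leq\ell_2$ and $w+(h-1)e_{\ell_2}<\ell_1$, then
$\CS_{\ell_2}\big(\CR_w[0,h)\big)\cpl\CD(X)$.
\end{lemma}

\begin{proof}
The map~\eqref{eq:Coh} is bijective for every difference of two points of
$\CR_w[0,h)$. So $\Phi$ is fully faithful on the generators and their shifts,
hence on the whole category. Its image is generated by part of a standard
rectangle.
\end{proof}

The next lemma says that a narrow set does not detect variables with a large
twist.

\begin{lemma}
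\label{lem:Invisible}
Let $r<r'\leq\ell_2$ and $w<e_{r+1}$. For every finite set
$\Omega\subseteq\{0,\ldots,w\}\times\Z$, extension of scalars is an
equivalence $\CS_r(\Omega)\simeq\CS_{r'}(\Omega)$.
\end{lemma}

\begin{proof}
The degrees of all variables have nonnegative first coordinate. Thus the
degree of a monomial containing some $y_j$ with $j>r$ has first coordinate at
least $e_{r+1}>w$. It follows that $(S_r)_{v-u}=(S_{r'})_{v-u}$ for all
$u,v\in\Omega$.
\end{proof}

\subsection{Two adjacent rectangles}
On $2r$ rows the functor $\Phi$ is no longer fully faithful, but it fails to
be so in one direction only.

\begin{lemma}
\label{lem:TwoWindows}
Assume that $w+(2r-1)e_r<\ell_1$, and put $\Omega^0:=\CR_w[0,r)$ and
$\Omega^1:=\CR_w[r,2r)$.
\begin{enumerate}
\item[(i)] $\Phi:\CS_r(\Omega^i)\to\CX_r(\Omega^i)$ is an equivalence for
$i=0,1$.
\item[(ii)] For $F\in\CS_r(\Omega^0)$ and $G\in\CS_r(\Omega^1)$ we have
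$$
\Phi:\Hom^\bullet(F,G)\xrightarrow{\ \sim\ }\Hom^\bullet(\Phi F,\Phi G)
\quad\mbox{and}\quad\Hom^\bullet(G,F)=0.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to check the assertions about morphisms on the generators. Let
$(a,b)=v-u$, where either $u$ and $v$ lie in the same rectangle, or
$u\in\Omega^0$ and $v\in\Omega^1$. Then $a\geq-w$ and $-r<b\leq2r-1$, so
that~\eqref{eq:Coh} is bijective. If instead $u\in\Omega^1$ and
$v\in\Omega^0$, then $b<0$ and $(S_r)_{v-u}=0$.
\end{proof}

\subsection{Moving a rectangle upwards}
The sections $y_1,\ldots,y_r$ have no common zero on $X_r$. So for each
$u\in\Z^2$ the Koszul complex
\begin{equation}
\label{eq:Koszul}
0\to\CO(u)\to\bigoplus_{j=1}^r\CO\big(u+(e_j,1)\big)\to\ldots\to
\CO\big(u+(s_r,r)\big)\to0
\end{equation}
is exact. This is the $V$-sequence of~\cite{AW}. Its summands are the line
bundles $\CO\big(u+(\sum_{j\in J}e_j,\#J)\big)$ for
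$J\subseteq\{1,\ldots,r\}$. It allows us to raise a rectangle by one row,
with an increase in width that does not depend on $\ell_1$.

\begin{lemma}
\label{lem:Raise}
If $w+s_r<\ell_1$, then $\CX_r\big(\CR_w[b,b+r)\big)$ is contained in
$\CX_r\big(\CR_{w+s_r}[b+1,b+r+1)\big)$ as a completable subcategory.
\end{lemma}

\begin{proof}
Let $M:=\CR_{w+s_r}[b+1,b+r)$, which is empty for $r=1$, and put
$$
\Omega:=M\cup\{(a,b)\mid0\leq a\leq w\},\qquad
\Omega':=M\cup\{(a+s_r,b+r)\mid0\leq a\leq w\}.
$$
For $u=(a,b)$ with $0\leq a\leq w$, all inner terms of~\eqref{eq:Koszul} are
sums of line bundles from $M$. Therefore $\CX_r(\Omega)=\CX_r(\Omega')$. Now
consider the inclusions
$$
\CR_w[b,b+r)\subseteq\Omega\quad\mbox{and}\quad
\Omega'\subseteq\CR_{w+s_r}[b+1,b+r+1).
$$
Each of the four sets lies in a standard rectangle and hence defines an
exceptional sequence on $X_r$. Both inclusions thus give completable
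subcategories, and Lemma~\ref{lem:Compl}~(i) applies.
\end{proof}

\section{The construction of cubes}
\label{sec:Cubes}

\subsection{Doubling}
We give $P\times\{0,1\}$ the product order, where $0<1$.

\begin{proposition}
\label{prop:Double}
Let $w':=w+rs_r$ and assume that $w'+(2r-1)e_r<\ell_1$. If
$\CS_r\big(\CR_w[0,r)\big)$ contains a completable $P$-sequence, then
$\CS_r\big(\CR_{w'}[0,2r)\big)$ contains a completable
$(P\times\{0,1\})$-sequence.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:TwoWindows} applies to $\Omega^0:=\CR_{w'}[0,r)$ and
$\Omega^1:=\CR_{w'}[r,2r)$. Denote the given $P$-sequence by $(E^0_p)$ and
its morphisms by $f_{pq}$. As $\CR_w[0,r)\subseteq\Omega^0$, it is
completable in $\CS_r(\Omega^0)$.

By Lemma~\ref{lem:TwoWindows}~(i), the objects $\Phi E^0_p$ form a
completable $P$-sequence in $\CX_r\big(\CR_w[0,r)\big)$. Applying
Lemma~\ref{lem:Raise} $r$ times, we see that they lie in $\CX_r(\Omega^1)$
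and form a completable $P$-sequence there. Using
Lemma~\ref{lem:TwoWindows}~(i) once more, we choose objects
$$
E^1_p\in\CS_r(\Omega^1)\quad\mbox{and isomorphisms}\quad
\Phi E^1_p\cong\Phi E^0_p.
$$
The $E^1_p$ generate a completable subcategory of $\CS_r(\Omega^1)$.

Lemma~\ref{lem:TwoWindows} gives $\Hom^\bullet(E^1_p,E^0_q)=0$ for all $p,q$.
For $i\leq j$ it shows that $\Phi$ and the chosen isomorphisms induce
bijections
$$
\Hom^\bullet(E^i_p,E^j_q)\xrightarrow{\ \sim\ }
\Hom^\bullet(\Phi E^0_p,\Phi E^0_q)=
\begin{cases}\kk\cdot\Phi f_{pq}&\mbox{if }p\leq q,\\
0&\mbox{otherwise.}\end{cases}
$$
These bijections are compatible with composition. So the objects $E^i_p$,
together with the preimages of the $\Phi f_{pq}$, form a
$(P\times\{0,1\})$-sequence.

Finally, we have the semiorthogonal decomposition
$$
\CS_r\big(\CR_{w'}[0,2r)\big)=
\big\langle\CS_r(\Omega^0),\,\CS_r(\Omega^1)\big\rangle.
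$$
For $i=0,1$ choose a full exceptional sequence of $\CS_r(\Omega^i)$ with a
subsequence generating $\langle E^i_p\mid p\in P\rangle$. Their concatenation
shows that our new sequence is completable.
\end{proof}

\subsection{Iteration}
After one doubling the rectangle has twice as many rows as there are fibre
variables. Lemma~\ref{lem:Invisible} restores the balance, so that we can
double again.

\begin{theorem}[Theorem C]
\label{thm:Cubes}
If $X=X(\ell_1,\ell_2;e)$ is $n$-lacunary, then $\CD(B_n)\cpl\CD(X)$.
\end{theorem}

\begin{proof}
Define $w_0:=0$ and $w_{k+1}:=w_k+2^ks_{2^k}$ for $0\leq k<n$. With $r=2^k$,
lacunarity yields
\begin{equation}
\label{eq:Width}
w_{k+1}\leq(1+4+\ldots+4^k)\,e_r\leq2r^2e_r<e_{r+1}\leq e_{\ell_2}
\end{equation}
and consequently
\begin{equation}
\label{eq:Room}
w_{k+1}+(2r-1)e_{\ell_2}<2r\,e_{\ell_2}\leq\ell_2e_{\ell_2}<\ell_1.
\end{equation}
We show by induction on $k\leq n$ that $\CS_{2^k}\big(\CR_{w_k}[0,2^k)\big)$
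contains a completable $B_k$-sequence. For $k=0$ we take the free module
$S_1$.

Let $k<n$ and $r=2^k$. By~\eqref{eq:Room} we may apply
Proposition~\ref{prop:Double}. As $B_{k+1}=B_k\times\{0,1\}$, we obtain a
completable $B_{k+1}$-sequence in $\CS_r\big(\CR_{w_{k+1}}[0,2r)\big)$.
By~\eqref{eq:Width} and Lemma~\ref{lem:Invisible},
$$
\CS_r\big(\CR_{w_{k+1}}[0,2r)\big)\simeq
\CS_{r'}\big(\CR_{w_{k+1}}[0,2r)\big)\quad\mbox{for all }r<r'\leq\ell_2.
$$
The choice $r'=2r$ completes the induction.

In the last step $k=n-1$ we may also choose $r'=\ell_2$. This gives
$$
\CD(B_n)\cpl\CS_{\ell_2}\big(\CR_{w_n}[0,2^n)\big)\cpl\CD(X),
$$
where the second relation follows from~\eqref{eq:Room} and
Lemma~\ref{lem:IntoX}.
\end{proof}

\section{From cubes to arbitrary exceptional sequences}
\label{sec:Posets}

We now work over $\Q$. In view of Lemma~\ref{lem:Glue}, our task is to
enlarge a poset $P$ so that a prescribed object of $\CD_\Q(P)$ becomes the
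projection of an exceptional object.

\subsection{Realising complexes by filtered spaces}
A {\em $P$-filtration} $Y_\bullet$ consists of a finite simplicial complex
$Y$ and subcomplexes $Y_p$, $p\in P$, each having a vertex, such that
$Y_q\subseteq Y_p$ for $p\leq q$. We count $\varnothing$ as a simplex of
dimension $-1$ in each of them. The augmented chain complexes $\rC(Y_p;\Q)$
then define an object $\rC(Y_\bullet)$ of $\CD_\Q(P)$.

The next proposition is a derived version of the realisation theorem for
multiparameter persistence modules, see~\cite{CZ} and~\cite{HOST}. Like that
theorem, it is proved by attaching cells. We use the following consequence of
Serre's work~\cite{Ser}: for a finite pointed complex $Z$, the stable
Hurewicz map $\pi^{\mathrm{st}}_j(Z)\otimes\Q\to\rH_j(Z;\Q)$ is bijective
for all $j$.

\begin{proposition}
\label{prop:Realise}
For every $N\in\CD_\Q(P)$ there are a $P$-filtration $Y_\bullet$ and an
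integer $t$ with $\rC(Y_\bullet)\cong N[t]$.
\end{proposition}

\begin{proof}
Represent $N$ by a bounded complex of projectives and argue by induction on
the number of indecomposable summands. The zero object is realised by a
point. Otherwise, removing one summand from the leftmost term exhibits $N$ as
the cone of a morphism $\varphi:h_p[j]\to N'$, where the claim holds for
$N'$. After a shift we may assume that $N'=\rC(Y_\bullet)$.
By~\eqref{eq:Yoneda}, $\varphi$ is a class in $\rH_j(Y_p;\Q)$.

Suspending $Y$ and all $Y_q$ simultaneously replaces $\rC(Y_\bullet)$ by its
shift $\rC(Y_\bullet)[1]$, and $j$ by $j+1$. Moreover, multiplying $\varphi$
by a nonzero rational number does not change its cone. By Serre's theorem we
may therefore assume that $j\geq1$ and $\varphi=g_\ast[S^j]$ for a continuous
map $g:S^j\to Y_p$. By simplicial approximation we can take $g$ to be
simplicial for some triangulation of $S^j$.

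Let $Z\supseteq Y_p$ be the simplicial mapping cone of $g$,
see~\cite[Section 2.C]{Hat}. Every simplex of $Z$ which is not in $Y_p$
contains a new vertex. We take the new vertices outside of $Y$, so that
$Y\cap Z=Y_p$. The relative homology $\gH_\bullet(Z,Y_p;\Q)$ is
one-dimensional and sits in degree $j+1$, and the boundary map sends a
generator to $\varphi$. Put $Y':=Y\cup Z$ and
$$
Y'_q:=\begin{cases}Y_q\cup Z&\mbox{if }q\leq p,\\
Y_q&\mbox{otherwise.}\end{cases}
$$
This is a $P$-filtration. Since $Y_q\cap Z=Y_p$ for $q\leq p$, there is an
exact sequence of complexes of functors
$$
0\to\rC(Y_\bullet)\to\rC(Y'_\bullet)\to
h_p\otimes\operatorname{C}(Z,Y_p;\Q)\to0.
$$
Its last term is quasi-isomorphic to $h_p[j+1]$. By~\eqref{eq:Yoneda}, the
connecting morphism $h_p[j]\to\rC(Y_\bullet)$ is determined by its effect on
homology at $p$, so it equals $\varphi$ up to sign. Hence
$\rC(Y'_\bullet)\cong\cone(\varphi)$.
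\end{proof}

\subsection{Every object is the projection of an exceptional one}
We convert a filtration into a larger poset by adjoining all sets of
vertices.

\begin{proposition}
\label{prop:Extend}
Let $N\in\CD_\Q(P)$. There is a finite poset $P'$ such that $\CD_\Q(P')$ has
a completable subcategory with a semiorthogonal decomposition
$\langle\CD_\Q(P),E\rangle$, where $E$ is exceptional and projects to a shift
of $N$.
\end{proposition}

\begin{proof}
Choose $Y_\bullet$ as in Proposition~\ref{prop:Realise}, and let $V$ be the
vertex set of $Y$ with some total order. Let $P'$ be the disjoint union of
$P$ and the set of all subsets of $V$. We extend the order of $P$ by
$$
\sigma\leq\tau\iff\sigma\supseteq\tau
\qquad\mbox{and}\qquad
p\leq\sigma\iff\sigma\in Y_p
$$
for $\sigma,\tau\subseteq V$ and $p\in P$, with no relations $\sigma\leq p$.
This is transitive because the $Y_p$ decrease with $p$ and are closed under
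taking faces. The subset $P$ is downward closed in $P'$. Therefore the $h_p$
with $p\in P$ generate a copy of $\CD_\Q(P)$, embedded through extension by
zero, and the projection to it is the restriction of functors to $P$.

Consider the Koszul complex
$$
E:=\Big[h_V\to\ldots\to\bigoplus_{\#\sigma=2}h_\sigma\to
\bigoplus_{\#\sigma=1}h_\sigma\to h_\varnothing\Big].
$$
Here $h_\sigma$ is placed in homological degree $\#\sigma-1$, and the
differential is the alternating sum of the maps
$h_\sigma\to h_{\sigma\setminus\{v\}}$. For $p\in P$, the complex $E(p)$ has
one basis vector for each $\sigma\in Y_p$. Thus $E|_P=\rC(Y_\bullet)$, which
is a shift of $N$.

For $\varnothing\neq\rho\subseteq V$, the complex $E(\rho)$ has one basis
vector for each $\sigma\subseteq\rho$. It is the augmented chain complex of a
simplex and hence acyclic. So $E$ is right orthogonal to
$\CB:=\langle h_\rho\mid\varnothing\neq\rho\subseteq V\rangle$. On the other
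hand, the quotient of $E$ by its last term $h_\varnothing$ belongs to $\CB$.
These two properties identify $E$, up to shift, with the left mutation of
$h_\varnothing$ through $\CB$. Therefore $E$ is exceptional, and
$$
\CD_\Q(P')=\langle\CD_\Q(P),\,\CB,\,h_\varnothing\rangle
=\langle\CD_\Q(P),\,E,\,\CB\rangle.
$$
As $\CD_\Q(P)$ and $\CB$ are generated by exceptional sequences of
projectives, the subcategory $\langle\CD_\Q(P),E\rangle$ is completable.
\end{proof}

\subsection{Universality}
Let $\CT$ be a category over $\Q$ with a full exceptional sequence, and let
$A$ be the dg endomorphism algebra of the sum of its members. For a field
$\kk\supseteq\Q$ we write $\CT_\kk$ for the category of perfect dg modules
over $A\otimes_\Q\kk$. Extension of scalars tensors all morphism spaces with
$\kk$ and takes full exceptional sequences to full exceptional sequences. In
particular, it preserves the relation $\cpl$.

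\begin{theorem}[Theorem B]
\label{thm:Universal}
Let $\CT$ be a proper, dg enhanced triangulated category over $\Q$ with a
full exceptional sequence. Then there is an $n$ such that
$\CT_\kk\cpl\CD(X)$ for every $n$-lacunary variety $X$ over a field
$\kk\supseteq\Q$.
\end{theorem}

\begin{proof}
We first show, by induction on the length of the sequence, that
$\CT\cpl\CD_\Q(P)$ for some nonempty finite poset $P$. For length at most one
we take a point.

Otherwise write $\CT=\langle\CA,F\rangle$, where $F$ is the last member of the
sequence, and let $N\in\CA$ be the projection of $F$. By induction we may
regard $\CA$ as a completable subcategory of some $\CD_\Q(P)$. Let $P'$ and
$E$ be given by Proposition~\ref{prop:Extend} for $N$. Then
$$
\langle\CA,E\rangle\cpl\langle\CD_\Q(P),E\rangle\cpl\CD_\Q(P').
$$
The projection of $E$ to $\CD_\Q(P)$ is a shift of $N$. It already lies in
$\CA$, so it is also the projection of $E$ to $\CA$. Now
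Lemma~\ref{lem:Glue} gives $\CT\simeq\langle\CA,E\rangle$, which completes
the induction.

Finally, let $\CT\cpl\CD_\Q(P)$ and $n:=\#P$. By~\eqref{eq:PosetCube} and
Theorem~\ref{thm:Cubes},
\[
\CT_\kk\cpl\CD_\kk(P)\cpl\CD_\kk(B_n)\cpl\CD(X).\qedhere
\]
\end{proof}

\section{Maximal sequences which are not full}
\label{sec:Phantoms}

\subsection{Krah's sequence over the rationals}
Let $Z$ be the blow-up of $\PP^2$ in ten distinct points. We denote the
exceptional curves by $C_1,\ldots,C_{10}$, their sum by $C$, and the pullback
of a line by $H$. The line bundles
\begin{equation}
\label{eq:Standard}
\CO,\;\CO(C_1),\ldots,\CO(C_{10}),\;\CO(H),\;\CO(2H)
\end{equation}
form a full exceptional sequence. Put $D_i:=-6H+2C-C_i$ and $F:=-19H+6C$.

\begin{theorem}[{\cite[Theorem 1.1]{Krah}}]
\label{thm:Krah}
For ten points of $\PP^2_\C$ in general position, the sequence
\begin{equation}
\label{eq:Krah}
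\CO,\;\CO(D_1),\ldots,\CO(D_{10}),\;\CO(F),\;\CO(2F)
\end{equation}
is exceptional, but not full.
\end{theorem}

To apply Theorem~\ref{thm:Universal} we need the points to be rational.

\begin{lemma}
\label{lem:KrahQ}
There are ten points in $\PP^2(\Q)$ such that~\eqref{eq:Krah} is exceptional,
but not full, over every field $\kk\supseteq\Q$.
\end{lemma}

\begin{proof}
Consider the family of blow-ups over the space of ten distinct points in
$\PP^2_\Q$. The locus $U$ where~\eqref{eq:Krah} is exceptional is open by
semicontinuity and nonempty by Theorem~\ref{thm:Krah}. Let $f:\CZ\to U$ be the
restricted family. Denote by $\CL_1,\ldots,\CL_{13}$ the line
bundles~\eqref{eq:Krah} on $\CZ$, and by $G_{13}$ the sum of the line
bundles~\eqref{eq:Standard}. For $i=13,\ldots,1$ define the perfect complex
$$
G_{i-1}:=\cone\big(\CL_i\otimes f^\ast Rf_\ast(\CL_i^{-1}\otimes G_i)
\to G_i\big).
$$
As $f$ is smooth and projective, this construction commutes with base change.
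On each fibre, and after any field extension, $G_0$ is thus the left mutation
of a generator through the sequence~\eqref{eq:Krah}. It vanishes if and only
if the sequence is full. Hence the locus where the sequence is not full is the
closed set $f(\supp G_0)$. By Theorem~\ref{thm:Krah} this set is dense, so it
equals $U$. Being a nonempty open subset of $(\PP^2_\Q)^{10}$, $U$ has a
rational point.
\end{proof}

\subsection{The phantom}
It remains to transport this sequence to a lacunary variety and to complete
it there.

\begin{theorem}[Theorem A]
\label{thm:Phantom}
There is an integer $n_0$ with the following property. Every $n_0$-lacunary
variety $X=X(\ell_1,\ell_2;e)$ over a field $\kk$ of characteristic zero
carries an exceptional sequence of length $\ell_1\ell_2$ which is not full.
Its right orthogonal is a phantom.
\end{theorem}

\begin{proof}
Let $Z$ be the surface over $\Q$ provided by Lemma~\ref{lem:KrahQ}. The
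category $\CT=\CD(Z)$ has the full exceptional sequence~\eqref{eq:Standard}.
Let $n_0$ be the integer attached to it by Theorem~\ref{thm:Universal}. Then
$\CD(Z_\kk)=\CT_\kk$ is equivalent to a completable subcategory of $\CD(X)$.

The sequence~\eqref{eq:Krah} is maximal in $\CD(Z_\kk)$, and its right
orthogonal $\CP$ is nonzero. By Lemma~\ref{lem:Compl}~(ii) it extends to an
exceptional sequence on $X$ of length $\rk\Ko(X)=\ell_1\ell_2$ with the same
right orthogonal. Hence the extended sequence is not full. Finally,
$$
\Z^{\ell_1\ell_2}\cong\Ko(X)\cong\Ko(\CP)\oplus\Z^{\ell_1\ell_2}
$$
shows that $\Ko(\CP)=0$.
\end{proof}

\begin{remark}
The proof uses Krah's example only as a counterexample to the fullness
conjecture which is defined over $\Q$. Any other such counterexample
reappears, with the same phantom, on a toric Fano variety of Picard rank two.
Moreover, applying Theorem~\ref{thm:Universal} to a direct sum of copies of
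$\CD(Z)$ shows that the number of pairwise orthogonal phantoms on these
varieties is unbounded.
\end{remark}

\end{document}
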